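\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\rG}{\mathrm G}
\newcommand{\Gmot}{\mathrm G_{\mathrm{mot}}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Hlim}{H_{\mathrm{lim}}}
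\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ord}{ord}

\title[Defect groups and the motivic Mumford--Tate conjecture]{Defect Groups and the Motivic Mumford--Tate Conjecture for hyper-K\"ahler Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ito and Zou identified the connected $\ell$-adic monodromy group of a hyper-K\"ahler variety with its Mumford--Tate group.
The motivic Mumford--Tate conjecture asserts that both equal the motivic Galois group.
We prove this up to the center for every hyper-K\"ahler variety with $b_2\geq5$: the defect group is commutative, and the three groups have the same derived subgroup.
For these varieties we also prove the full motivic conjecture in degrees at most six, and hence in all degrees when the dimension is at most six.
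The proof makes the motivic Galois group act locally over the base of a Lagrangian fibration.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The motivic Mumford--Tate conjecture}
Let $X$ be a smooth projective variety over a finitely generated subfield $F\subset\C$.
Three algebraic groups act on its total cohomology: the $\ell$-adic algebraic monodromy group $\rG_\ell(X)$, the Mumford--Tate group $\MT(X)$, and Andr\'e's motivic Galois group $\Gmot(X)$ of $X_\C$ \cite{And96b}.
The last one contains $\MT(X)$ and, after extension of scalars, $\rG_\ell(X)^\circ$.
The \emph{motivic Mumford--Tate conjecture} is the assertion
\begin{equation}\label{eq:MMT}
\rG_\ell(X)^\circ=\MT(X)_{\Q_\ell}=\Gmot(X)_{\Q_\ell}.
\end{equation}
Its degree-$i$ part is the same assertion for the images of these groups in $\GL(H^i)$.
The first equality is the usual Mumford--Tate conjecture.
The second says that Hodge classes on powers of $X$ are motivated, which implies that they are absolute Hodge.

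Suppose that $X$ is hyper-K\"ahler.
Andr\'e \cite{And96a} proved \eqref{eq:MMT} in degree two when $b_2\geq4$.
For the four known deformation types it holds in all degrees; see Soldatenkov \cite{Sol22}, Floccari--Fu--Zhang \cite{FFZ} and the references there.
These proofs start from an explicit member of each deformation class.
For arbitrary $X$, Ito and Zou \cite[Theorem~2.5]{IZ}, building on Tang--Zou \cite{TZ}, proved the first equality in \eqref{eq:MMT}.
Their argument gives no upper bound for $\Gmot(X)$.

For $b_2\geq4$, the failure of the second equality is measured by the \emph{defect group} $P(X)$ of \cite{FFZ}.
This is a reductive group which centralizes $\MT(X)$ and generates $\Gmot(X)$ together with it.
It is conjectured to be trivial.
The cohomology ring alone does not force it to be small: for a generalized Kummer fourfold, the group of ring automorphisms fixing $H^2$ contains the orthogonal group of an $80$-dimensional space.
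Our first result holds in every dimension and for every deformation type with $b_2\geq5$.

\begin{mainthm}[Theorem~\ref{thm:commutative}]\label{thm:A}
Let $X$ be a hyper-K\"ahler variety over $F$ with $b_2(X)\geq5$.
Then $P(X)$ is central in $\Gmot(X)$, and for every prime $\ell$ we have
\[
(\rG_\ell(X)^\circ)^{\der}=\MT(X)^{\der}_{\Q_\ell}=\Gmot(X)^{\der}_{\Q_\ell}.
\]
With coefficients in $\overline\Q$, the Andr\'e motive of $X_\C$ is a direct sum of twists of abelian motives by motives of rank one and Hodge type $(0,0)$.
\end{mainthm}

The proof also locates the possible twists, and this allows us to remove them in the following cases.

\begin{mainthm}[Theorem~\ref{thm:abelian}]\label{thm:B}
Let $X$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item For $i\leq6$, the motive $\mathfrak h^i(X_\C)$ is abelian and \eqref{eq:MMT} holds in degree $i$.
In particular, Hodge classes of codimension at most three on $X_\C$ are absolute Hodge.
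\item Suppose that $\dim X\leq6$, or that some projective deformation of $X_\C$ has a Lagrangian fibration with irreducible fibers.
Then the whole motive of $X_\C$ is abelian, and \eqref{eq:MMT} holds.
\end{enumerate}
\end{mainthm}

The hypothesis $b_2\geq5$ serves only to make the Beauville--Bogomolov--Fujiki (BBF) form isotropic over $\Q$.
We do not prove that $P(X)$ is trivial, or even finite, in general.
Remark~\ref{rem:left} describes what is left.

\subsection{Localization over the base of a Lagrangian fibration}
The hyper-K\"ahler SYZ conjecture has been proved by Engel--Mauri \cite{EM} and by OpenAI \cite{OAI}.
Since $P(X)$ is a deformation invariant, we may therefore assume that $X$ has a Lagrangian fibration.
The main step is the following.

\begin{mainthm}[Theorem~\ref{thm:local}]\label{thm:C}
Let $\pi\colon X\to B$ be a Lagrangian fibration of a complex projective hyper-K\"ahler variety.
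Every element of $P(X)(\C)$ is induced by an endomorphism of $R\pi_*\C$ which respects the cup product on each stalk.
\end{mainthm}

We use two algebraic structures on the same manifold.
Hyper-K\"ahler rotation turns $\pi$ into a special Lagrangian fibration on the fibers of a maximal degeneration, as in Gross--Tosatti--Zhang \cite{GTZ}.
An estimate from pluripotential theory shows that, up to an arbitrarily small uniform error, $\pi$ factors through the special fiber of a semistable model.
Nearby cycles then provide the local action in Theorem~\ref{thm:C}.
This picture is suggested by the conjectures of Kontsevich--Soibelman \cite{KS} and by the $P=W$ theorem of Harder--Li--Shen--Yin \cite{HLSY}.

We then return to the original complex structure.
By Ng\^o's support theorem, $P(X)$ acts through endomorphisms of certain local systems built from components of fibers.
These endomorphisms are motivic, so they commute with $P(X)$.
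Hence $P(X)$ is commutative.

\subsection*{Outline}
Section~\ref{sec:motives} treats defect groups and their behavior under deformation and degeneration.
Section~\ref{sec:analysis} contains the analytic estimate and the construction of semistable models.
Section~\ref{sec:support} gives the form of the support theorem that we need.
The three theorems are proved in Section~\ref{sec:main}.

\subsection*{Notation and conventions}
Varieties are complex unless a field $F$ is mentioned, and hyper-K\"ahler varieties are projective.
Cohomology has rational coefficients by default.
We write $q$ for the BBF form and $\sigma$ for a holomorphic symplectic form.
The Fubini--Study form $\omega_\FS=dd^c\log|Z|$ represents $c_1(\mathcal O(1))$, and $\omega_u=\omega+dd^cu$.

\section{Motivic Galois groups and defect groups}\label{sec:motives}

\subsection{The defect group}
Let $\cG$ be the Tannaka group of Andr\'e motives over $\C$ for the Betti realization.
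It is pro-reductive.
Let $\cN\subset\cG$ be the normal subgroup acting trivially on $H^1$ of every abelian variety.
A motive is \emph{abelian} if $\cN$ acts trivially on it.
By \cite[Th\'eor\`eme~0.6.2]{And96b}, the motivic Galois group of an abelian motive is its Mumford--Tate group.

Let $X$ be a hyper-K\"ahler variety with $b_2\geq4$, and define $P(X)$ as the image of $\cN$ in $\GL(H^\bullet(X))$.
It is reductive.
The motive $\mathfrak h^2(X)$ is abelian \cite{And96a}, so $P(X)$ acts by graded ring automorphisms fixing $H^2(X)$.
It therefore commutes with the Looijenga--Lunts--Verbitsky (LLV) algebra.

Let $A$ be a Kuga--Satake variety of $X$.
By Verbitsky's results, the Hodge structure $H^\bullet(X)$ comes from a representation of $\MT(A)$, which acts through the LLV algebra and the grading; see \cite[Lemma~5.6]{IZ}.
Thus $\MT(X\times A)\simeq\MT(A)=\Gmot(A)$, and this group commutes with $P(X)$.
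It follows that
\begin{equation}\label{eq:splitting}
\Gmot(X\times A)=\MT(A)\times P(X),\qquad \Gmot(X)=\MT(X)\cdot P(X).
\end{equation}
The group $P(X)$ and this decomposition are due to Floccari--Fu--Zhang \cite[Section~1.3]{FFZ}.

\subsection{Nearby cycles}
The group $\cG$ is the reductive quotient of the Tannaka group of Nori motives over $\C$ \cite[Section~10.2]{HMS}.
We fix a Levi section.
Then $\cG$ acts on every Nori motive, compatibly with morphisms and tensor products, and the resulting representation is isomorphic to the weight-graded one.
We use the six operations on Nori motivic sheaves, their $\infty$-categorical enhancement, and their compatibility with the Betti and Hodge realizations \cite{IM,Ter,Tub}.
We call an object or a map \emph{motivic} if it lifts to this setting.

Let $S$ be a smooth curve with a function $\tau$ whose only zero is a simple zero at a point $0$.
Let $\cY\to S$ be a projective family, smooth outside $0$ and semistable at $0$.
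For small $\tau>0$ there is a continuous specialization map $\spe\colon Y_\tau\to Y_0$ such that $R\spe_*\Q$ is the nearby cycle complex $\psi$, with its product \cite{Cle}.
This map moves points by a distance tending to zero with $\tau$.
Put $\Hlim^\bullet=H^\bullet(Y_0,\psi)=H^\bullet(Y_\tau)$.

\begin{lem}\label{lem:nearby}
Let $D$ run over the unions of irreducible components of $Y_0$.
\begin{enumerate}
\item The diagram of complexes $D\mapsto R\Gamma(\spe^{-1}D,\Q)$ is motivic, and so are the cup products on its cohomology.
\item Each simple constituent of $H^k(\spe^{-1}D)$ is a Tate twist of a summand of $\mathfrak h^l(T)$, with $T$ smooth projective and $l\leq k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $i$ and $j$ be the inclusions of $Y_0$ and its complement.
We have $\psi=i^*j_*\tau^*\mathcal Log$, where the logarithm sheaf $\mathcal Log$ is a motivic ind-algebra on $\mathbb G_m$ with graded pieces $\Q(-a)$, $a\geq0$; see \cite[Section~3.6]{Ayo}.
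Since $R\Gamma(\spe^{-1}D,\Q)=R\Gamma(Y_0,\psi\otimes\Q_D)$, this gives (1).

The same formula reduces (2) to the case of $H^k(D,i^*j_*\Q)$.
For $p>0$, the sheaf $R^pj_*\Q$ is the sum of the sheaves $\Q_E(-p)$, where $E$ runs over the $p$-fold intersections of components of $Y_0$.
So it suffices to treat $H^l$ of projective varieties for $l\leq k$.
This is done by a smooth projective hypercovering.
\end{proof}

By proper base change, $\Hlim^\bullet$ can also be computed on $S$ from the direct image of $\Q$.
In this form it is defined for every smooth projective family over $S\setminus\{0\}$ with unipotent local monodromy.
The K\"unneth isomorphisms and the restriction map from the cohomology of the total space are motivic.

\subsection{Parallel transport}
The deformation invariance below is essentially in \cite{FFZ,Sol22}.
We include a proof because we also need it for limits.

\begin{prop}\label{prop:flat}
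Parallel transport between hyper-K\"ahler varieties with $b_2\geq4$, along any deformation of compact hyper-K\"ahler manifolds, commutes with $\cN$.
For a semistable degeneration of such varieties, so does the identification $H^\bullet(Y_\tau)=\Hlim^\bullet$.
\end{prop}

\begin{proof}
First consider a smooth projective family $\cX$ over a smooth connected variety.
After a finite \'etale base change, there is a Kuga--Satake abelian scheme $\mathcal A$ \cite{And96a}, and the Zariski closure $\Gamma$ of the monodromy on $W=H^\bullet(X_s)\oplus H^1(A_s)$ is connected.
By Deligne's theorems, $\Gamma$ is semisimple and lies in $\MT(X_s\times A_s)$ for very general $s$.
Hence it acts faithfully on $H^1(A_s)$.

Let $g\in\cN(\C)$.
Write $g_s$ and $g_{s'}$ for its actions on two fibers, identified with $W_\C$ along a path.
We allow $s'$ to be a limit, in which case the same base change makes the local monodromy unipotent.
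By the global invariant cycle theorem, the $\Gamma$-invariants in $W^{\otimes a}$ are restrictions of classes on fiber products of copies of $\cX$ and $\mathcal A$.
The restriction maps are motivic, so $g_s$ and $g_{s'}$ preserve these invariants and agree on them.
The invariants include a nondegenerate element of $W^{\otimes2}$.
Thus $g_s^{-1}g_{s'}$ fixes all $\Gamma$-invariant tensors, and so belongs to $\Gamma(\C)$.
Both factors are trivial on $H^1(A_s)$; for a limit this follows from Lemma~\ref{lem:nearby}(2).
Therefore $g_s=g_{s'}$.

Projective points are dense in Kuranishi spaces, so it remains to compare two projective fibers over a contractible Kuranishi space $\Delta$.
The pairs $(s,\omega)$, with $s\in\Delta$ and $\omega$ a K\"ahler class on $X_s$, form a connected manifold.
The pairs with $\omega$ rational are dense in it.
It suffices to show that $g_s$ is constant on the rational pairs near any given pair $(s_0,\omega_0)$.

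Since $b_2\geq4$, there is a K\"ahler class $\omega_1$ on $X_{s_0}$ not proportional to $\omega_0$.
The hypersurfaces $\omega_0^\perp$ and $\omega_1^\perp$ of $\Delta$ meet transversally at $s_0$.
Fix a small ball around $s_0$.
For rational classes $h_i$ sufficiently close to $\omega_i$, the two hypersurfaces $h_i^\perp$ in this ball are connected, they meet, and $h_i$ is ample along $h_i^\perp$.
The families over them are locally pulled back from Hilbert schemes, so $g_s$ is constant on their union.
Now keep $h_1$ fixed and let $h_0$ vary.
\end{proof}

\section{Lipschitz maps on degenerating Calabi--Yau manifolds}\label{sec:analysis}

\subsection{An estimate for envelopes}
The next lemma says that a function with small gradient is close to its plurisubharmonic envelope outside a set of small capacity.
Its constants do not involve curvature.
The type of gradient condition used here comes from the complex Sobolev spaces of Dinh--Sibony \cite{DS}.

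\begin{lem}\label{lem:envelope}
Let $Y$ be a projective manifold of dimension $d$, let $\omega$ be a K\"ahler form in an ample class, and put $V=\int_Y\omega^d$.
Let $f$ be a smooth function with $df\wedge d^cf\leq A\omega$, and let $v$ be the largest $\omega$-psh function with $v\leq f$.
If $u$ is smooth and $\omega$-psh, and $\osc u\leq\Lambda A$ with $\Lambda\geq1$, then
\[
\int_Y\exp\Bigl(\frac{f-v}{2^dA}\Bigr)\,\omega_u^d\leq3^d\Lambda V.
\]
\end{lem}

\begin{proof}
The function $v$ is $C^{1,1}$, and $\omega_v^d$ vanishes on $\{v<f\}$ \cite{Ber}.
Dividing $\omega,f,u,v$ by $A$, we may assume that $A=1$.
Put $w=f-v\geq0$ and
\[
I_j=\int_Ye^{2^{-j}w}\,\omega_u^j\wedge\omega_v^{d-j}.
\]
Then $I_0=V$.
Fix $j<d$, and write $a=2^{-j}$, $T=\omega_u^j\wedge\omega_v^{d-1-j}$, and
\[
M=\int e^{aw}\,\omega\wedge T,\qquad E=\int e^{aw}\,dw\wedge d^cw\wedge T.
\]
Since $\omega_v=\omega+dd^cf-dd^cw$, integration by parts and the Cauchy--Schwarz inequality give
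\[
I_j=M-a\int e^{aw}\,dw\wedge d^cf\wedge T+aE\geq M-\frac a2(E+M)+aE.
\]
Hence $M\leq2I_j$ and $aE\leq2I_j$.
We also have
\[
\int du\wedge d^cu\wedge T=\int(\sup u-u)(\omega_u-\omega)\wedge T\leq\Lambda V.
\]
A further integration by parts now yields
\[
I_{j+1}=\int e^{aw/2}\,\omega\wedge T-\frac a2\int e^{aw/2}\,dw\wedge d^cu\wedge T
\leq M+\frac a2\sqrt{E\Lambda V}\leq2I_j+\sqrt{I_j\Lambda V}.
\]
By induction, $I_j\leq3^j\Lambda V$.
\end{proof}

\subsection{Approximation by Bergman functions}
Let $S$ be a smooth algebraic curve with a local parameter $t$ at a point $0$.
Let $\cX\subset\PP^N\times(S\setminus\{0\})$ be a smooth family of connected projective $d$-folds with trivial canonical bundle.
Put $\lambda=-\log|t|$, and let
\[
\omega=\omega_\FS+dd^c\varphi,\qquad\sup\varphi=0,
\]
be the Ricci-flat K\"ahler form on $X_t$.
In this subsection, $C$ denotes constants depending only on the family, and pointwise norms are Fubini--Study norms.
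For $x\in X_t$, choose unitary coordinates $(Z_0,Z')$ with $x=[1:0]$, and put $\mathbb B(x,\rho)=\{|Z'/Z_0|<\rho\}$.

\begin{lem}\label{lem:bounds}
There is $R\geq1$ such that the following hold for all small $t\ne0$.
\begin{enumerate}
\item For each $x\in X_t$, the manifold $X_t$ contains a holomorphic graph of slope at most one over the ball of radius $e^{-R\lambda}$ in $T_xX_t$, and this graph contains $X_t\cap\mathbb B(x,e^{-R\lambda})$.
\item We have $|\varphi|\leq R\lambda$, $\omega\leq e^{R\lambda}\omega_\FS$, and $|d\varphi|\leq e^{R\lambda}$.
\end{enumerate}
\end{lem}

\begin{proof}
The supremum of the radii for which (1) holds is a semialgebraic function of $t$, locally bounded below away from $0$.
It is therefore at least a power of $|t|$.
For the same reason, the norm of an algebraic relative volume form lies between $|t|^{C}$ and $|t|^{-C}$.
Hence $\omega^d\leq e^{C\lambda}\omega_\FS^d$.

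The bound $|\varphi|\leq C\lambda$ is Li's uniform estimate \cite[Theorem~1.4]{Li}.
The Chern--Lu inequality for the inclusion $X_t\to\PP^N$ gives
\[
\Delta_\omega(\log\tr_\omega\omega_\FS-C\varphi)\geq\tr_\omega\omega_\FS-Cd.
\]
By the maximum principle, $\omega_\FS\leq e^{C\lambda}\omega$.
Together with the volume bound, this gives $\omega\leq e^{C\lambda}\omega_\FS$.
Thus $\varphi$ and its Fubini--Study Laplacian are bounded by $e^{C\lambda}$.
The interior gradient estimate on the rescaled graphs of (1) finishes the proof.
\end{proof}

We combine these lemmas with Demailly's approximation method \cite{Dem92}.
The Ohsawa--Takegoshi--Manivel theorem will be used in the following form.
If $y\in X_t$ and $\phi$ is a continuous $m\omega_\FS$-psh function, then there is $s\in H^0(X_t,K_{X_t}(m+d+1))$ with
\begin{equation}\label{eq:OT}
|s(y)|=e^{\phi(y)},\qquad\int_{X_t}|s|^2e^{-2\phi}\,\omega_\FS^d\leq C,
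\end{equation}
where $C$ depends only on $d$.
This is \cite[Theorem~4.1]{Dem00}, applied to the zero set of $d$ general linear forms which vanish at $y$ and are nearly unitary coordinates on $T_yX_t$.

\begin{prop}\label{prop:bergman}
Let $m$ be sufficiently large, and let $t$ be sufficiently small in terms of $m$.
For every smooth function $f$ on $X_t$ with $df\wedge d^cf\leq\omega/\lambda$, there are bases $(s_i)$ and $(s'_i)$ of $H^0(X_t,K_{X_t}(m+d+1))$ such that
\[
\sup_{X_t}\Bigl|f-\frac1{2\sqrt m\,\lambda}\log\frac{\sum|s_i|^2}{\sum|s_i'|^2}\Bigr|\leq\frac{C\log m}{\sqrt m}.
\]
\end{prop}

\begin{proof}
Put $f_1=\lambda f/\sqrt m$ and $G=m(\varphi+f_1)$.
Then $df_1\wedge d^cf_1\leq A\omega$ with $A=\lambda/m$.
Let $(s_i)$ be an orthonormal basis for the norm $\|s\|^2=\int|s|^2e^{-2G}\omega_\FS^d$.
We claim that
\begin{equation}\label{eq:bergman}
\Bigl|\frac12\log\sum|s_i|^2-G\Bigr|\leq C\lambda\log m.
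\end{equation}
The proposition follows by subtracting the same estimate for $f=0$.

Fix $x\in X_t$, and recall that $\sum|s_i(x)|^2=\sup_{s\neq0}|s(x)|^2/\|s\|^2$.
Put $\rho=e^{-2R\lambda}$.
By Lemma~\ref{lem:bounds}, $G$ varies by at most one on the graph over the ball of radius $\rho$ in $T_xX_t$.
Regard sections as functions on this graph, using its coordinates and $Z_0$.
The mean value inequality and Cauchy's estimate give
\begin{equation}\label{eq:cauchy}
|s|+|ds|\leq e^{G(x)+C\lambda}\|s\|
\end{equation}
over the ball of radius $\rho/2$.
This proves the upper bound in \eqref{eq:bergman}.

For the lower bound, put $\rho'=e^{-m\lambda}$ and
\[
u=\frac12\log\frac{\rho'^2|Z_0|^2+|Z'|^2}{|Z_0|^2+|Z'|^2}-\varphi.
\]
The form $\omega_u$ is the pullback of $\omega_\FS$ under the dilation by $1/\rho'$ centered at $x$.
By Lelong's lower bound for the volume of an analytic set in a ball, $\omega_u^d$ has mass at least $1/C$ on $X_t\cap\mathbb B(x,\rho')$.
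Moreover, $\osc u\leq(m+R)\lambda\leq2m^2A$.
Let $v$ be the $\omega$-psh envelope of $f_1$.
Lemma~\ref{lem:envelope} provides a point $y\in X_t\cap\mathbb B(x,\rho')$ with
\[
m(f_1-v)(y)\leq C\lambda\log m.
\]
Apply \eqref{eq:OT} at $y$ with $\phi=m(\varphi+v)\leq G$.
We obtain a section with $\|s\|\leq C$ and $|s(y)|\geq e^{G(x)-C\lambda\log m}$.
By \eqref{eq:cauchy}, its values at $x$ and $y$ differ by at most $e^{G(x)+C\lambda-m\lambda}$.
For large $m$ this is negligible compared with $|s(y)|$, which proves \eqref{eq:bergman}.
\end{proof}

\subsection{Semistable models}
The bases in Proposition~\ref{prop:bergman} depend on $t$ in an uncontrolled way.
We replace them by an algebraic family of bases with the same topological behavior.

\begin{thm}\label{thm:model}
Let $t_k\to0$, and let $f_k\colon X_{t_k}\to\R^a$ be smooth maps such that $|f_k|$ and $|\log|t_k||\cdot|df_k|_\omega^2$ are bounded independently of $k$.
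For every $\eta>0$, there are a semistable model $\cY$ of a base change of $\cX$, an index $k$, and a homeomorphism $\theta\colon X_{t_k}\to Y_\tau$ such that
\begin{enumerate}
\item $\theta$ induces on cohomology the parallel transport along a path in $S\setminus\{0\}$;
\item for each component $E$ of $Y_0$, the set $f_k(\theta^{-1}\spe^{-1}E)$ has diameter less than $\eta$.
\end{enumerate}
\end{thm}

\begin{proof}
After multiplying all $f_k$ by a large constant, it suffices to bound by $8$ the oscillation of each coordinate $f_k^\alpha$ on $\theta^{-1}\spe^{-1}E$.
By Proposition~\ref{prop:bergman}, there are a fixed $m$ and numbers $r_k\to0$ in $(0,1)$ such that, for large $k$,
\[
|f_k^\alpha-l^\alpha|\leq1,\qquad\text{where}\quad l^\alpha=\frac{\log Q^\alpha}{\log(1/r)},\quad Q^\alpha=\frac{\sum_i|s_{i,\alpha}|^2}{\sum_i|s'_{i,\alpha}|^2},
\]
for $r=r_k$ and suitable bases of $H^0(X_{t_k},K_{X_{t_k}}(m+d+1))$.
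Choose an integer $J$ with $|f_k^\alpha|+1\leq J$ for all $k$ and $\alpha$.

Let $\mathcal S$ be the variety parametrizing a point $t\in S\setminus\{0\}$ together with $2a$ such bases.
Over $\mathcal S\times(0,1)$, consider the semialgebraic family formed by $X_t$ and its subsets
\[
\{Q^\alpha r^j\leq1\}=\{l^\alpha\leq j\},\qquad\{Q^\alpha r^j\geq1\}=\{l^\alpha\geq j\}\qquad(j\in\mathbb Z,\ |j|\leq J).
\]
By Hardt's theorem \cite[Theorem~9.3.2]{BCR}, it is trivial over each member of a finite partition of $\mathcal S\times(0,1)$ into connected semialgebraic sets.
One member $\Sigma$ contains our data for infinitely many $k$.
Fix one such $k$.
For any point of $\Sigma$, the trivialization gives a homeomorphism $\theta$ from $X_{t_k}$ to the corresponding fiber.
It satisfies (1), and on that fiber
\begin{equation}\label{eq:hardt}
|l^\alpha|\leq J,\qquad|f_k^\alpha\circ\theta^{-1}-l^\alpha|\leq2.
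\end{equation}

By curve selection, $\Sigma$ contains a semialgebraic arc along which $t$ and $r$ tend to zero.
Parametrize it by $r=\tau^{2b}$, with $b$ a sufficiently divisible positive integer.
Its coordinates in $\mathcal S$ are then convergent Laurent series in $\tau$, algebraic over $\C(\tau)$.
They define a morphism to $\mathcal S$ from a punctured algebraic curve with local parameter $\tau$.
Pull back $\cX$ to this curve.
The maps to projective spaces given by
\[
[s_{i,\alpha}]_i,\qquad[s'_{i,\alpha}]_i,\qquad[\tau^{bj}s_{i,\alpha}:s'_{i,\alpha}]_i\quad(|j|\leq J)
\]
are morphisms for $\tau\neq0$.
Choose a model on which they all extend, and a semistable model $\cY$ dominating it.
The last step replaces $\tau$ by a root and $b$ by a multiple.

Fix $\alpha$, a component $E$ of $Y_0$, and a point $y\in E$.
Near $y$, the function $Q^\alpha$ is a positive continuous multiple of $|g|^2$, where $g$ is a ratio of one $s_{i,\alpha}$ and one $s'_{i',\alpha}$.
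For each $|j|\leq J$, either $g\tau^{bj}$ or its inverse is holomorphic at $y$.
The number $n_E=-\ord_E(g)/b$ does not depend on $y$.
It is the limit of $l^\alpha$ at a general point of $E$, so $|n_E|\leq J$.

If $j>n_E$, then $g\tau^{bj}$ vanishes along $E$, so it is holomorphic at $y$.
Hence $l^\alpha\leq j+o(1)$ near $y$ as $\tau\to0$.
Similarly, $l^\alpha\geq j-o(1)$ near $y$ if $j<n_E$.
By compactness, $|l^\alpha-n_E|\leq2$ on a fixed neighborhood of $E$ for all small $\tau>0$.
This neighborhood contains $\spe^{-1}E$ when $\tau$ is small.
By \eqref{eq:hardt}, we conclude that $|f_k^\alpha-n_E|\leq4$ on $\theta^{-1}\spe^{-1}E$.
\end{proof}

\section{The decomposition theorem for Lagrangian fibrations}\label{sec:support}

Let $X$ be a hyper-K\"ahler variety of dimension $2n$, and let $\pi\colon X\to B$ be a Lagrangian fibration, with $B$ normal and projective.
Let $B^\circ$ be the open set over which $B$ and $\pi$ are smooth.
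We recall three results of Matsushita \cite{Mat00,Mat16}.
Every fiber $X_b$ has dimension $n$; the form $\sigma$ vanishes on a resolution of $X_b$; and for $b\in B^\circ$ the fiber is an abelian variety for which $H^2(X)\to H^2(X_b)$ has rank one.
Fix an ample class $\kappa$ and a K\"ahler form in it, also denoted by $\kappa$.

The decomposition theorem gives
\[
R\pi_*\Q[2n]\simeq\bigoplus_j\cP_j[-j],\qquad\cP_j=\bigoplus_Z\cP_{j,Z},
\]
where $\cP_{j,Z}$ is the intersection complex of a local system $\cL_{j,Z}$ on a small dense open subset $Z^\circ$ of a subvariety $Z\subset B$.
We call $Z$ a \emph{support} if some $\cP_{j,Z}$ is nonzero.
If $r=\dim Z$, then $\cL_{j,Z}=\mathcal H^{-r}(\cP_j)|_{Z^\circ}$ is canonically a subquotient of $R^{2n+j-r}\pi_*\Q|_{Z^\circ}$.
For the perverse filtration we have
\[
\gr H^\bullet(X)=\bigoplus_ZM_Z,\qquad M_Z=\bigoplus_jH^\bullet(B,\cP_{j,Z}).
\]

The shape of the $\cL_{j,Z}$ is described by Ng\^o's support theorem \cite[Section~7]{Ngo}, which de Cataldo--Kim--Schnell \cite{dCKS} extended to Lagrangian fibrations.
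We need the isomorphism in that theorem to be given by the cup product, so we include a proof along the same lines.

\subsection{Torus actions near a fiber}
For $b\in B$, choose a small connected neighborhood $U$ with $H^\bullet(\pi^{-1}U)=H^\bullet(X_b)$.
Define an alternating form on $H^1(X_b)$ by
\[
\Phi(\alpha,\beta)=\int_{X_{b'}}\alpha\,\beta\,\kappa^{n-1},\qquad b'\in U\cap B^\circ.
\]

\begin{lem}\label{lem:torus}
There are a compact torus acting on $\pi^{-1}U$ over $U$ and a linear map $\alpha\mapsto\xi_\alpha$ from $H^1(X_b,\R)$ to its Lie algebra such that $\beta(\xi_\alpha)=\Phi(\alpha,\beta)$ for every invariant closed $1$-form $\beta$.
\end{lem}

\begin{proof}
The class of $\sigma$ vanishes on a resolution of $X_b$, hence on $X_b$ by \cite[8.2.7]{Del}.
Write $\sigma=d\vartheta$ on $\pi^{-1}U$, with $\vartheta$ smooth.
For a real closed $1$-form $\alpha$ with integral class, put
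\[
a(b')=\int_{X_{b'}}\vartheta\wedge\alpha\wedge\kappa^{n-1},\qquad b'\in U\cap B^\circ.
\]
Let $\gamma\in H_1(X_{b'},\mathbb Z)$ be Poincar\'e dual to $\alpha\kappa^{n-1}$.
Since the fibers are Lagrangian, $da(w)=\pm\int_\gamma\iota_w\sigma$ for each tangent vector $w$ at $b'$.
Thus $a$ is holomorphic.
It is bounded near each point of $U$, because the fibers have constant volume.
By normality it extends to $U$.

The Hamiltonian flow of $\pi^*a$ preserves the fibers and is therefore complete.
By the formula for $da$, its real orbits on a smooth fiber are loops of period one and class $\pm\gamma$.
By continuity it defines a circle action on $\pi^{-1}U$.
The circle actions attached to an integral basis of $H^1(X_b)$ commute, and suitable signs give the assertion.
\end{proof}

\begin{lem}\label{lem:rank}
If $b$ is a general point of an $r$-dimensional subvariety $Z\subset B$, then $\Phi$ has rank at least $2r$.
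\end{lem}

\begin{proof}
Choose functions $z_1,\dots,z_r$ near $b$ which restrict to coordinates on $Z$.
By generic smoothness, applied to a stratification of $\pi^{-1}Z$, the forms $\pi^*dz_i$ are independent at every point of $X_b$.
Their Hamiltonian flows define a locally free action of $\C^r$ on the reduced fiber.
Let $G$ be the Zariski closure of $\C^r$ in the automorphism group of that fiber.
It is connected and commutative.
A closed $G$-orbit $O$ is an abelian variety of dimension at least $r$, and $H_1(G)\to H_1(O)$ is surjective.

Each $\gamma\in H_1(G)$ defines a derivation $\partial_\gamma$ of $H^\bullet(X_b)$ of degree $-1$.
The number $\partial_\gamma\partial_{\gamma'}\kappa\in H^0(X_b)=\Q$ is, up to sign, the value of $\kappa|_O$ on $(\gamma,\gamma')$.
This pairing has rank $2\dim O\geq2r$.
For $\beta\in H^1(X_b)$, apply $\partial_\gamma$ to the relation $\beta\kappa^n=0$.
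We get
\[
(\partial_\gamma\beta)\,\kappa^n=n\,\beta\,(\partial_\gamma\kappa)\,\kappa^{n-1}.
\]
Hence $\Phi(\partial_{\gamma'}\kappa,\partial_\gamma\kappa)$ is a fixed nonzero multiple of $\partial_\gamma\partial_{\gamma'}\kappa$.
\end{proof}

\subsection{The support theorem}
For a support $Z$ of dimension $r$, put $L_Z=\cL_{-r,Z}$, and let $V_Z$ be the quotient of $R^1\pi_*\Q|_{Z^\circ}$ by the radical of $\Phi$.

\begin{prop}\label{prop:strings}
We have $\cL_{j,Z}=0$ for $|j|>r$.
The local system $V_Z$ has rank $2r$, and the cup product induces isomorphisms
\[
L_Z\otimes\textstyle\bigwedge^iV_Z\xrightarrow{\ \sim\ }\cL_{i-r,Z}\qquad(0\leq i\leq2r).
\]
\end{prop}

\begin{proof}
The vanishing for $j>r$ holds because the fibers have dimension $n$.
Relative hard Lefschetz then gives it for $j<-r$.

Let $b\in Z$ be general.
Over $U$, the complex $R\pi_*\R$ is represented by the differential forms invariant under the torus of Lemma~\ref{lem:torus}.
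It carries the contractions $\iota_\alpha$ with $\xi_\alpha$ and the multiplications by invariant closed $1$-forms $\beta$.
Operators of the same kind anticommute, and $\iota_\alpha\beta+\beta\iota_\alpha=\Phi(\alpha,\beta)$.
They induce operators of degrees $-1$ and $1$ on the graded space $\mathsf L=\bigoplus_j(\cL_{j,Z})_b\otimes\R$.

Choose a complement $V$ of the radical in $H^1(X_b,\R)$.
The operators attached to $V$ make $\mathsf L$ a module over the Clifford algebra of $V\oplus V^\vee$.
Hence $\mathsf L=\bigwedge^\bullet V\otimes\mathsf L_0$, where $\mathsf L_0$ is the common kernel of the $\iota_\alpha$ for $\alpha\in V$.
Now $\mathsf L$ is nonzero and lies in degrees $[-r,r]$, while $\dim V\geq2r$ by Lemma~\ref{lem:rank}.
So $\dim V=2r$, and $\mathsf L_0$ is the part of degree $-r$.
An element of the radical preserves $\mathsf L_0$ and raises degrees, so it acts by zero.
\end{proof}

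Through Proposition~\ref{prop:strings}, the algebra $\End(L_Z)$ acts on each $\cP_{j,Z}$, and hence on $M_Z$.

\begin{cor}\label{cor:motivic}
The group $\cG$ preserves the perverse filtration of $H^\bullet(X)$ and the summands $M_Z$ of $\gr H^\bullet(X)$.
Its action on $M_Z$ commutes with $\End(L_Z)$.
\end{cor}

\begin{proof}
The perverse filtration and the decomposition by supports are motivic; see \cite{IM}, and \cite{dCM} for Andr\'e motives.
The cup product is motivic too.
Thus $V_Z$, which is the image of $R^1\pi_*\Q$ in $\mathcal Hom(L_Z,\cL_{1-r,Z})$, is motivic, and so are the isomorphisms of Proposition~\ref{prop:strings}.

Relative hard Lefschetz identifies $L_Z(-r)$ with the subquotient $\cL_{r,Z}$ of $R^{2n}\pi_*\Q$.
On a finite \'etale cover of $Z^\circ$, the latter sheaf is a sum of copies of $\Q(-n)$ indexed by the components of the fiber.
Therefore every endomorphism of the local system $L_Z$ is motivic.
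The same then holds for the induced endomorphisms of $\cP_{j,Z}$ and $M_Z$.
\end{proof}

We also need the following fact about $V_B=R^1\pi_*\Q|_{B^\circ}$.

\begin{lem}\label{lem:faithful}
The algebra $\End(V_B\otimes\C)$ acts faithfully on the summand $IH^1(B,V_B\otimes\C)$ of $\gr H^2(X,\C)$.
\end{lem}

\begin{proof}
Each isotypic component of the semisimple local system $V_B\otimes\R$ is a variation of Hodge structure, and its polarization gives a flat section of $\bigwedge^2V_B\otimes\R$.
By the global invariant cycle theorem and Matsushita's rank-one result, these sections span a line.
So there is only one component, and $\End(V_B\otimes\R)$ is a simple algebra.
It thus suffices to show that $IH^1(B,V_B)\neq0$.

Otherwise, the class of $\sigma$ on $\pi^{-1}B^\circ$ would come from $H^2(B^\circ,\C)$.
By strictness of the Hodge filtration, it would come from a logarithmic $2$-form on $B^\circ$.
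Logarithmic forms inject into cohomology, so $\sigma$ would be the pullback of that form.
This is impossible, since $\sigma$ is nondegenerate.
\end{proof}

\section{Motivic Mumford--Tate conjecture for hyper-K\"ahler varieties}\label{sec:main}

\subsection{The local action}\label{subsec:local}
Keep the notation of Section~\ref{sec:support}.
Embed $B$ in a projective space, and that space smoothly in some $\R^a$.
Put $e=\pi^*c_1(\mathcal O(1))$, so that $q(e)=0$.

By \cite{Mat16}, the fibration and its map to projective space deform along the hypersurface $e^\perp$ of the Kuranishi space.
The points at which $[\operatorname{Re}\sigma]$ and $[\operatorname{Im}\sigma]$ span a rational plane are dense in $e^\perp$.
They correspond to projective varieties of maximal Picard rank.

\begin{lem}\label{lem:rotation}
For every $\eta>0$, there are a semistable degeneration $\cY$ of hyper-K\"ahler varieties and a homeomorphism $\theta\colon X\to Y_\tau$, inducing a parallel transport on cohomology, such that
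\begin{enumerate}
\item the mixed Hodge structure $\Hlim^\bullet$ has only Hodge types $(p,p)$;
\item $\pi(\theta^{-1}\spe^{-1}E)$ has diameter less than $\eta$ for each component $E$ of $Y_0$.
\end{enumerate}
\end{lem}

\begin{proof}
A small deformation changes the map $X\to\R^a$ by a uniformly small amount.
So we may assume that $X$ has maximal Picard rank.
Scale $\sigma$ so that $h=[\operatorname{Re}\sigma]$ is rational.
Then $[\operatorname{Im}\sigma]=cv$, with $v$ rational and $c>0$.

For $s>0$, let $g_s$ be the Ricci-flat metric with K\"ahler form $\omega_s$ in the class $\kappa+se$.
Define $\mu>0$ by $\mu^2q(h)=q(\kappa+se)$, so that $\mu^2\asymp s$ as $s\to\infty$.
Then $(\omega_s,\mu\operatorname{Re}\sigma,\mu\operatorname{Im}\sigma)$ is a hyper-K\"ahler triple for $g_s$.
Let $X^{(s)}$ be the same manifold with the complex structure whose K\"ahler form is $\mu\operatorname{Re}\sigma$.
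It is polarized by $h$, its Ricci-flat metric in that class is $g_s/\mu$, and its period is
\begin{equation}\label{eq:period}
[\kappa+se-\sqrt{-1}\,\mu cv].
\end{equation}
Tosatti's Schwarz lemma \cite[Lemma~3.1]{Tos} gives $\pi^*\omega_\FS\leq C\omega_s/s$ on all of $X$ for $s\geq1$.
Consequently,
\begin{equation}\label{eq:lipschitz}
|d\pi|^2_{g_s/\mu}\leq C'/\mu.
\end{equation}

The rational subspace $\langle e,\kappa,v\rangle\subset h^\perp$ has signature $(2,1)$ and defines a modular curve.
The periods \eqref{eq:period} lie on it and tend to the cusp $e$.
In the upper half plane attached to this cusp, their imaginary part is proportional to $\mu$.
Polarized hyper-K\"ahler varieties of a fixed type have a quasi-projective moduli space, on which the period map is algebraic and quasi-finite; see \cite[Section~1]{GHS}.
Hence the $X^{(s)}$ lie on an algebraic curve in that space.

A finite cover of a dense open subset of this curve carries a polarized family and maps quasi-finitely to the modular curve.
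Passing to a component, we obtain a family $\cX\to S\setminus\{0\}$ as in Section~\ref{sec:analysis}, embedded by a fixed multiple of $h$, with $0$ above the cusp.
We also obtain sequences $s_k\to\infty$ and $t_k\to0$ with $X_{t_k}\simeq X^{(s_k)}$ as polarized varieties.
The standard parameter at the cusp is a power of $t$ times a unit, so $|\log|t_k||\asymp\mu(s_k)$.

By \eqref{eq:lipschitz}, Theorem~\ref{thm:model} applies to the maps $\pi\colon X_{t_k}\to\R^a$.
This gives (2).
The identity map $X\to X^{(s_k)}$ induces parallel transport along a twistor line, so $\theta$ induces a parallel transport.
Finally, the logarithm of the unipotent monodromy is a nonzero nilpotent element of $\mathfrak{so}(\langle e,\kappa,v\rangle)$, and hence has nonzero square on $H^2$.
For such degenerations, (1) is \cite[Theorem~3.8]{Sol20}.
\end{proof}

\begin{thm}\label{thm:local}
There are a degeneration as in Lemma~\ref{lem:rotation} and, for each $g\in\cG(\C)$, an endomorphism $u_g$ of $R\pi_*\C$ with the following properties.
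\begin{enumerate}
\item On $H^\bullet(X,\C)=\Hlim^\bullet\otimes\C$, the map $u_g$ induces the action of $g$ on the limit motive.
For $g\in\cN(\C)$, this is also its action on the motive of $X$.
\item For each $b\in B$, the ring $H^\bullet(X_b)$ underlies a graded algebra of Nori motives on which $g$ acts by $u_g$.
Its constituents are as in Lemma~\ref{lem:nearby}\textup{(2)}.
\end{enumerate}
\end{thm}

The motive in (2) comes from the degeneration. It is not the motive of the variety $X_b$.

\begin{proof}
Choose a triangulation of $B$ for which $K=R\pi_*\Q$ is constructible.
Complexes constructible for this triangulation are equivalent to diagrams of complexes on its poset of simplices.
The diagram of $K$ sends a simplex $\Delta$ to the sections $K(\Delta)$ over its open star.
These compute the stalk of $K$ at any interior point of $\Delta$.

Fix $\delta>0$ with $3\delta<1/(2n+1)$.
For $i=1,2,3$, let $A_i(\Delta)\subset B$ be the set of points whose barycentric coordinates at all vertices of $\Delta$ are at least $i\delta$.
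It is compact and star-shaped about the barycenter of $\Delta$, compatibly with the triangulation.
Thus restriction identifies $K(\Delta)$ with $R\Gamma(\pi^{-1}A_i(\Delta),\Q)$.

Apply Lemma~\ref{lem:rotation} with $\eta$ smaller than all the distances from $A_{i+1}(\Delta)$ to $B\setminus A_i(\Delta)$.
For $i=1,2$, let $W_i(\Delta)$ be the union of those sets $\theta^{-1}\spe^{-1}E$ which meet $\pi^{-1}A_{i+1}(\Delta)$.
Then
\begin{equation}\label{eq:nested}
\pi^{-1}A_3(\Delta)\subset W_2(\Delta)\subset\pi^{-1}A_2(\Delta)\subset W_1(\Delta)\subset\pi^{-1}A_1(\Delta),
\end{equation}
and all five sets decrease as $\Delta$ grows.
Restriction gives maps of diagrams
\[
K(\Delta)\xrightarrow{\ i\ }R\Gamma(W_1(\Delta),\Q)\xrightarrow{\ p\ }K(\Delta)
\]
whose composite is the identity.
The middle diagram is motivic by Lemma~\ref{lem:nearby}.
An element $g\in\cG(\C)$ is an automorphism of the complexified Betti functor, so it acts on the complexification of this diagram.
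Define $u_g=p\circ g\circ i$.

The construction extends to the empty simplex, for which all sets in \eqref{eq:nested} equal $X$.
This shows that $u_g$ induces $g$ on $\Hlim^\bullet\otimes\C$.
The rest of (1) is Proposition~\ref{prop:flat}.

On cohomology, $p$ is a surjective ring homomorphism.
By \eqref{eq:nested}, the map $H^\bullet(\pi^{-1}A_2(\Delta))\to H^\bullet(W_2(\Delta))$ is injective.
So $\ker p$ is the kernel of the motivic map $H^\bullet(W_1(\Delta))\to H^\bullet(W_2(\Delta))$.
The stalk is therefore a motivic quotient algebra of $H^\bullet(W_1(\Delta))$, and on it $u_g=g\circ p\circ i=g$.
\end{proof}

\subsection{Commutativity of the defect group}
The endomorphism $u_g$ acts on each $\cP_{j,Z}\otimes\C$.
Write $u_{g,Z}$ for its action on $L_Z\otimes\C$.

\begin{lem}\label{lem:action}
If $g\in\cG(\C)$ acts trivially on $\Hlim^2$, then $u_g$ acts on $M_Z\otimes\C$ through the element $u_{g,Z}\in\End(L_Z\otimes\C)$.
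\end{lem}

\begin{proof}
By Theorem~\ref{thm:local}(1) and Lemma~\ref{lem:faithful}, $u_g$ is the identity on $R^1\pi_*\C$ over $B^\circ$.
Thus, for any $b\in B$ and $\alpha\in H^1(X_b,\C)$, the class $u_g\alpha-\alpha$ vanishes on nearby smooth fibers and lies in the radical of $\Phi$.
Hence $u_g$ is the identity on $V_Z\otimes\C$.
By Theorem~\ref{thm:local}(2), it respects cup products on stalks.
It therefore acts as $u_{g,Z}\otimes1$ on the local systems of Proposition~\ref{prop:strings}.
An endomorphism of an intersection complex is determined by its action on the local system.
\end{proof}

Let $\chi$ be an irreducible constituent of $L_Z\otimes\C$.
Write $L_{Z,\chi}$ for its isotypic component and $M_{Z,\chi}$ for the corresponding summand of $M_Z\otimes\C$.
We consider only pairs $(Z,\chi)$ with $M_{Z,\chi}\neq0$.
For these, the matrix algebra $\End(L_{Z,\chi})$ acts faithfully on $M_{Z,\chi}$.

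\begin{prop}\label{prop:characters}
The group $P(X)$ acts on $M_{Z,\chi}$ by a character $c_{Z,\chi}$.
For $g\in\cN(\C)$, the restriction of $u_{g,Z}$ to $L_{Z,\chi}$ is the scalar $c_{Z,\chi}(g)$.
These characters embed $P(X)_\C$ in a torus.
\end{prop}

\begin{proof}
Let $g\in\cN(\C)$.
By Theorem~\ref{thm:local}(1), it acts trivially on $\Hlim^2$.
By Lemma~\ref{lem:action}, it acts on $M_{Z,\chi}$ through an element of $\End(L_{Z,\chi})$.
By Corollary~\ref{cor:motivic}, this element is central, and hence scalar.
Finally, the reductive group $P(X)$ acts faithfully on $\gr H^\bullet(X)$.
\end{proof}

Now let $X$ be any hyper-K\"ahler variety whose BBF form is isotropic over $\Q$.
This forces $b_2\geq4$, and by Meyer's theorem it holds whenever $b_2\geq5$.
Some deformation of $X$ has Picard group generated by an isotropic class, which is then nef up to sign.
The SYZ theorem \cite{EM,OAI} states that every nef isotropic line bundle on a compact hyper-K\"ahler manifold is semiample.
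So this deformation has a Lagrangian fibration.
Deforming it further as in Section~\ref{subsec:local}, we can make it projective of maximal Picard rank.

\begin{thm}\label{thm:commutative}
Let $X$ be a hyper-K\"ahler variety over $F$ with isotropic BBF form.
Then $P(X)$ is commutative, and all the conclusions of Theorem~\ref{thm:A} hold.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:flat}, we can compute $P(X)$ on a projective deformation with a Lagrangian fibration.
It is commutative by Proposition~\ref{prop:characters}.
Since it centralizes $\MT(X)$, it is central in $\Gmot(X)$ by \eqref{eq:splitting}, and $\Gmot(X)^{\der}=\MT(X)^{\der}$.
The comparison with the $\ell$-adic group is the equality $\rG_\ell(X)^\circ=\MT(X)_{\Q_\ell}$ of \cite[Theorem~2.5]{IZ}.
For the last assertion, every irreducible representation of $\MT(A)\times P(X)$ over $\overline\Q$ is the tensor product of a representation of $\MT(A)$ and a character of $P(X)$.
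\end{proof}

\subsection{Abelian motives}
We return to a Lagrangian fibration $\pi\colon X\to B$.

\begin{lem}\label{lem:trivial}
The character $c_{Z,\chi}$ is trivial if $\chi$ is the constant local system, or if $Z$ has codimension at most one.
\end{lem}

\begin{proof}
Suppose that $\chi$ is constant.
Then $M_{Z,\chi}$ contains the nonzero space $H^0(Z^\circ,L_Z)$.
By the proof of Corollary~\ref{cor:motivic}, this is a sum of Tate motives, so $c_{Z,\chi}=1$.
This covers $Z=B$, since $L_B=\Q$.

Suppose that $Z$ is a divisor, and let $b\in Z$ be general.
Let $W\subset(L_Z)_b$ be the rational subspace whose complexification is the sum of the $(L_{Z,\chi'})_b$ over the Galois conjugates $\chi'$ of $\chi$.
All the spaces $M_{Z,\chi'}$ are nonzero.
Since $\dim Z=n-1$, the space $W$ is a subquotient of $H^2(X_b)$.
It is stable under every $u_g$, so Theorem~\ref{thm:local}(2) makes it a representation of $\cG$.

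For $z\in\C^\times$, let $g_z\in\cG(\C)$ be the element acting by $z^{p-q}$ in Hodge type $(p,q)$.
By Lemma~\ref{lem:rotation}(1), it acts trivially on $\Hlim^\bullet$.
By Lemma~\ref{lem:action} and the faithfulness of the actions on the $M_{Z,\chi'}$, it acts trivially on $W$.
Thus $W$ is spanned by Hodge classes.
Its constituents are twists of summands of $\mathfrak h^l(T)$ with $l\leq2$, so they are Tate motives by the Lefschetz $(1,1)$ theorem.
Hence $\cN$ acts trivially on $W$, and $c_{Z,\chi}=1$ by Proposition~\ref{prop:characters}.
\end{proof}

\begin{thm}\label{thm:abelian}
Let $X$ be a hyper-K\"ahler variety over $F$ with isotropic BBF form.
\begin{enumerate}
\item The group $P(X)$ acts trivially on $H^i(X_\C)$ for $i\leq6$.
\item The group $P(X)$ is trivial if $\dim X\leq6$.
It is also trivial if some projective deformation of $X_\C$ has a Lagrangian fibration for which every $L_Z$ is constant, for example one with irreducible fibers.
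\end{enumerate}
Consequently, all the conclusions of Theorem~\ref{thm:B} hold.
\end{thm}

\begin{proof}
(1) By Proposition~\ref{prop:flat}, we may replace $X$ by a complex variety of maximal Picard rank with a Lagrangian fibration $\pi$.
Let $H'\subset H^i(X)$ be the sum of the nontrivial isotypic components for $P(X)$.
It is a submotive, and we must show that it vanishes.

Let $D$ be the preimage in $X$ of the union of the supports of codimension at least two.
As $\pi$ is equidimensional, $D$ has codimension at least two.
The kernel of $H^i(X)\to H^i(X\setminus D)$ is a submotive containing the cohomology of all summands of $R\pi_*\Q$ with these supports.
By Lemma~\ref{lem:trivial}, $P(X)$ acts trivially on the quotient by this kernel, so the kernel contains $H'$.
By \cite[8.2.8]{Del} and semisimplicity, $H'$ is isomorphic to a summand of
\[
\bigoplus_k\mathfrak h^{i-2c_k}(D_k)(-c_k),
\]
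where the $D_k$ are resolutions of the components of $D$ and the $c_k\geq2$ are their codimensions.
For $i\leq5$ this motive is abelian, so $H'=0$.

Let $i=6$.
By the Lefschetz $(1,1)$ theorem, the Hodge classes in $H'$ are motivated.
They are therefore fixed by $P(X)$, and so they vanish.
On the other hand, $H'$ is stable under the subalgebra $\mathfrak{so}(H^2(X))$ of the LLV algebra.
The operator acting by $p-q$ on $H^{p,q}$ is the standard semisimple element of $\mathfrak{so}(\langle\sigma,\bar\sigma,\kappa\rangle)\simeq\mathfrak{sl}_2(\C)$.
Its eigenvalues on $H'_\C$ are even, so it has a nonzero kernel there unless $H'=0$.
Since $\langle\sigma,\bar\sigma\rangle$ is defined over $\Q$, this operator is a scalar multiple of a rational one.
Its kernel is thus spanned by Hodge classes.
We conclude that $H'=0$.

(2) If $\dim X\leq6$, use (1) and Poincar\'e duality.
If every $L_Z$ is constant, use Proposition~\ref{prop:characters} and Lemma~\ref{lem:trivial}.
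If there were a support $Z\neq B$, then both $Z$ and $B$ would contribute to $H^{2n}(X_b)$ for general $b\in Z$, by Proposition~\ref{prop:strings}.
So when all fibers are irreducible, $B$ is the only support.

A motive on which $P(X)$ acts trivially is abelian, and its motivic Galois group is then its Mumford--Tate group.
Together with \cite[Theorem~2.5]{IZ}, this proves Theorem~\ref{thm:B}.
\end{proof}

\begin{rem}\label{rem:left}
For isotropic BBF form, the full conjecture \eqref{eq:MMT} is now equivalent to the triviality of the characters $c_{Z,\chi}$ for which $Z$ has codimension at least two and $\chi$ is nonconstant.
Such $\chi$ arise from the permutation of the components of the fibers along $Z$.
Our argument does not determine these characters.
It also does not apply to anisotropic BBF forms, which can occur only for $b_2\leq4$.
\end{rem}

\end{document}
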